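\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Unknotted closed orbits]{Unknotted closed orbits and disc-like sections on $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every flow transverse to the fibration of a knot exterior in $S^3$ has an unknotted closed orbit, and every right-handed flow on $S^3$ has a global surface of section which is a disc. No invariant volume is assumed.
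\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth vector field without zeros on the unit sphere $S^3\subset\R^4$, and consider the equation
\begin{align}\label{eq:ode}
\dot x=X(x).
\end{align}
A closed orbit is \emph{unknotted} if it bounds an embedded disc. A \emph{global surface of section} is a compact embedded surface, bounded by closed orbits, whose interior is transverse to $X$ and is met by every other orbit in forward and backward time. When such a surface is a disc, \eqref{eq:ode} reduces to the iteration of one disc diffeomorphism.

Our subject is the existence of unknotted closed orbits and of such discs. Some hypothesis is needed, because \eqref{eq:ode} may have no closed orbit at all \cite{Kup}. Unknotted closed orbits have been found for Morse--Smale fields by handle decompositions \cite{Wada}, for Reeb fields by pseudoholomorphic curves \cite{HWZ96}, and for real analytic steady Euler flows \cite{EG}. Disc-like sections exist for dynamically convex Reeb fields \cite{HWZ98}. We treat two classes of fields that are defined by topological conditions alone and may be both dissipative and chaotic.

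The first class goes back to Birman and Williams \cite{BW}. They raised the problem of determining which knots must occur among the closed orbits of a field transverse to the fibration of a fibered knot $K$. If $K$ is the figure-eight knot, all knots occur \cite{Ghr}. Ghrist and Kin \cite{GK} extended this to a large family, which includes all fibered two-bridge knots other than torus knots. These results depend on special features of the monodromy and leave open whether
\begin{align}\label{eq:q1}
\text{every fibered knot forces an unknotted closed orbit.}
\end{align}
No other knot type can be forced by every $K$, since the Seifert flows of two different torus knots have only the unknot in common.

The second class was introduced by Ghys \cite{Ghys}. Its definition uses the linking number $\Lk(\mu,\nu)$ of invariant measures and the rotation number $\rho(P)$ of a closed orbit in the Seifert framing. Both are recalled in Section \ref{s:prel}.

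\begin{definition}\label{def:rh}
The field $X$ is \emph{right-handed} if $\rho(P)>0$ for every closed orbit $P$, and $\Lk(\mu,\nu)>0$ for all ergodic probability measures $\mu,\nu$ that are not both carried by the same closed orbit.
\end{definition}

Ghys proved that every closed orbit of a right-handed field binds an open book whose pages are global surfaces of section (see also \cite{FH}). His theorem neither supplies a closed orbit nor controls the genus, which grows like the square of the period \cite{DR}. This leads to the question whether
\begin{align}\label{eq:q2}
\text{every right-handed field has a disc-like global surface of section.}
\end{align}
A right-handed field that preserves a volume form is a multiple of a Reeb field by a theorem of Prasad \cite{Pra}, and then \eqref{eq:q2} follows from \cite{HWZ96} and \cite{Ghys}. We know of no published result on \eqref{eq:q2} for general right-handed fields.

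Both \eqref{eq:q1} and \eqref{eq:q2} are true.

\begin{theorem}\label{thm:fibered}
Let $E\subset S^3$ be the compact exterior of a fibered knot and $\theta:E\to\R/\Z$ its fibration. Every smooth vector field $Y$ on $E$ that is tangent to $\partial E$ and satisfies $d\theta(Y)>0$ has a closed orbit in $E$ which is unknotted in $S^3$.
\end{theorem}

\begin{theorem}\label{thm:disc}
Every right-handed vector field on $S^3$ has an unknotted closed orbit $P$ that bounds a disc-like global surface of section.
\end{theorem}

The disc has consequences for the remaining orbits.

\begin{corollary}\label{cor}
Let $X$ be right-handed and $P$ as in Theorem \ref{thm:disc}.
\begin{itemize}
\item[(i)] Every closed orbit of $X$ is a strongly quasipositive knot.
\item[(ii)] If $1/\rho(P)$ is not an integer, then $P$ forms a Hopf link with a second closed orbit.
\end{itemize}
\end{corollary}

For instance, the figure-eight knot is fibered but is never a closed orbit of a right-handed field. For Reeb fields, (i) follows from a remark in \cite{FH}. The hypothesis in (ii) cannot be dropped. To see this, add to the Hopf field the horizontal lift of the field $\dot z=z^2$ on the Riemann sphere. All orbits then converge to the fiber over $z=0$, whose rotation number is $1$. The resulting field is right-handed and has exactly one closed orbit.

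The strategy is taken from Schneider's work on closed magnetic geodesics \cite{Sch}. He counts only those closed curves that bound a disc, evaluates the count on a model by homotopy invariance, and bounds the length by applying the Gau{\ss}--Bonnet formula to the disc. Here the count is a fixed point index restricted to unknotted orbits, as in the work of Asimov and Franks \cite{AF}. It is set up in Section \ref{s:prel}. The model is the Nielsen--Thurston normal form of the monodromy, and in Section \ref{s:model} we show that its count is not zero. The main point is that a part of the model can be completed to a Reeb flow on $S^3$ without adding an unknot. Section \ref{s:apriori} bounds the period of a closed orbit by the Euler characteristic of a spanning surface, with positive linking in the role of positive curvature. The theorems and the corollary are deduced in Section \ref{s:existence}.

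\section{Preliminaries}\label{s:prel}
All vector fields are smooth and have no zeros, and closed orbits are traversed once. We often use the classical fact that a satellite of a nontrivial knot is nontrivial, in the following form:
\begin{align}\label{eq:satellite}
\parbox{0.8\textwidth}{if a solid torus $V\subset S^3$ contains an unknot that is nonzero in $H_1(V)$, then the core of $V$ is unknotted.}
\end{align}

The linking number of two disjoint loops in $S^3$ is the double integral of
\begin{align*}
L(p,v;q,w)=\frac{(\pi-\alpha)\cos\alpha+\sin\alpha}{4\pi^2\sin^3\alpha}\,\det(p,v,q,w),
\end{align*}
where $\alpha$ is the spherical distance from $p$ to $q$ (see \cite{DG}). The coefficient is smooth for $p\ne q$ and is bounded by $C|p-q|^{-3}$. For a field $Y$ on $S^3$ with flow $\Phi^t$ we put
\begin{align*}
G_Y(p,q):=L(p,Y(p);q,Y(q))\quad\text{for }p\neq q,\qquad G_Y(p,p):=0.
\end{align*}

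\begin{lemma}\label{lem:passage}
If $|Y|\ge 1/\Lambda$ and $\|Y\|_{C^1}\le\Lambda$, then for all $p,q\in S^3$
\begin{align*}
\int_0^1|G_Y(p,\Phi^tq)|\,dt\le C(\Lambda).
\end{align*}
\end{lemma}
\begin{proof}
Write $x=x(t)=\Phi^tq$. Cut $[0,1]$ into a bounded number of intervals $J$ on which $|x(t)-x(t')|\ge|t-t'|/(2\Lambda)$. Let $d$ be the minimum of $|x-p|$ on $J$, attained at $t_0$, and let $\sigma=t-t_0$. Since $|x-x(t_0)|\le2|x-p|$, we have $d^2+\sigma^2\le C|x-p|^2$. Moreover,
\begin{align*}
\det\big(p,Y(p),x,Y(x)\big)=\det\big(p,Y(p),\,x-p-\sigma Y(p),\,Y(x)-Y(p)\big).
\end{align*}
The third column on the right has length at most $C(d+\sigma^2)$, and the fourth at most $C|x-p|$. Hence $|G_Y(p,x)|\le C(d+\sigma^2)/(d^2+\sigma^2)$. The integral of this function over $J$ is bounded independently of $d$.
\end{proof}

For invariant probability measures $\mu,\nu$ the lemma gives $\int|G_Y(p,q)|\,d\mu(q)\le C$ for all $p$. We may therefore define
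\begin{align*}
u_{Y,\mu}(p):=\int G_Y(p,q)\,d\mu(q),\qquad \Lk(\mu,\nu):=\int u_{Y,\mu}\,d\nu .
\end{align*}
For the pairs in Definition \ref{def:rh} this is the usual asymptotic linking number of typical orbits (see \cite{CI,Ghys} and \cite[Sec.~3]{Pra}).

Let $P$ be a closed orbit of $Y$ with period $T$ and invariant probability measure $\mu_P$. Integrating $L$ over $P$ in the second variable gives a $1$-form $b_P$ on $S^3\setminus P$. Its integral over any loop is the linking number with $P$, so it is closed, and
\begin{align}\label{eq:bP}
b_P(Y)=T\,u_{Y,\mu_P}.
\end{align}
We denote by $E_P$ the compact manifold obtained from $S^3$ by replacing each point of $P$ with its circle of normal directions. The field $Y$ lifts to a smooth field on $E_P$ tangent to the boundary, where it generates the linearized flow. Let $\eta$ be a smooth closed $1$-form on $E_P$ with the same periods as $b_P$. The \emph{rotation number} $\rho(P)$ is $T$ times the time average of $\eta(Y)$ along an orbit in $\partial E_P$. It depends neither on the orbit nor on $\eta$.

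The plane bundle $TS^3/\R Y$ is trivial, so there is a field $e$ on $S^3$ which is nowhere parallel to $Y$. We orient this bundle so that a positive basis followed by $Y$ is positive. The \emph{self-linking number} $\slk(P)$ is the linking number of $P$ with its push-off along $e$. On $\partial E_P$ we use as coordinates the time $t\in\R/T\Z$ and the angle $\vartheta\in\R/\Z$ measured from $e$. Then
\begin{align}\label{eq:class}
[\eta|_{\partial E_P}]=\big[d\vartheta+\slk(P)\,dt/T\big],
\qquad\text{and so}\qquad |\rho(P)-\slk(P)|\le CT.
\end{align}
Here $C$ is a bound for $|\dot\vartheta|$. It depends only on $\Lambda$, on $e$, and on a lower bound for the angle between $e$ and the line $\R Y$.

We call $P$ \emph{binding} if $\eta$ can be chosen with $\eta(Y)>0$ on $E_P$. In that case $\eta=d\theta$ for a fibration $\theta:E_P\to\R/\Z$. Its fibers, the \emph{pages}, are connected, have one boundary circle, and realize the genus $g(P)$ of the knot $P$. The next lemma is a case of the criterion of Schwartzman and Fried \cite{Schw,Fried}, used in the same way in \cite{Ghys}.

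\begin{lemma}\label{lem:binding}
If $\rho(P)>0$ and $\Lk(\mu_P,\nu)>0$ for every ergodic $\nu\ne\mu_P$, then $P$ is binding.
\end{lemma}
\begin{proof}
Let $\nu$ be an ergodic probability measure on $E_P$. If $\nu$ is carried by $\partial E_P$, then $\int\eta(Y)\,d\nu=\rho(P)/T>0$. Otherwise it is carried by $S^3\setminus P$, where $\eta-b_P$ is exact and both $\eta(Y)$ and $b_P(Y)$ are bounded. Comparing their time averages along the return times of a typical recurrent point, we get
\begin{align*}
\int\eta(Y)\,d\nu=\int b_P(Y)\,d\nu=T\Lk(\mu_P,\nu)>0.
\end{align*}
Thus $\eta(Y)$ has positive integral for every invariant probability measure on the compact space $E_P$. Its averages over a sufficiently long time $R$ are then positive everywhere, and we may replace $\eta$ by $R^{-1}\int_0^R(\Phi^t)^*\eta\,dt$.
\end{proof}

The following known identity (compare \cite{DR}) is our substitute for the Gau{\ss}--Bonnet formula.

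\begin{lemma}\label{lem:euler}
If $P$ is binding with page $\Sigma$, then $\slk(P)=-\chi(\Sigma)=2g(P)-1$.
\end{lemma}
\begin{proof}
Over the interior of $\Sigma$ we identify $T\Sigma$ with $TS^3/\R Y$. This orients $\Sigma$ and turns $e$ into a tangent field without zeros. The projection $E_P\to S^3$ sends vectors tangent to $\partial E_P$ to multiples of $Y$. Hence, near $\partial\Sigma$, the inward normal of $\Sigma$ is close modulo $Y$ to the radial direction pointing away from $P$, whose angle with $e$ is $\vartheta$. Since $d\theta(Y)>0$, the oriented curve $\partial\Sigma$ runs once along $P$ in the direction of $Y$. By \eqref{eq:class}, $\vartheta$ changes by $-\slk(P)$ along it. So $e$ turns $\slk(P)$ times relative to the normal, and the Poincar\'e--Hopf theorem gives $0=\chi(\Sigma)+\slk(P)$.
\end{proof}

We now define the degree. Let $E$ and $\theta$ be as in Theorem \ref{thm:fibered} and put $\Sigma=\theta^{-1}(0)$. Let $\mathcal Y$ be the convex set of fields on $E$ that are tangent to $\partial E$ and satisfy $d\theta(Y)=1$. Each $Y\in\mathcal Y$ has a return map $\phi=\Phi^1|_\Sigma$. We call $c\in\pi_1(E)$ \emph{prime} if $n:=\theta_*(c)>0$ and $c$ is not a proper power. For prime $c$ let
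\begin{align*}
Z(Y,c):=\{x\in\Fix(\phi^n):\ \Phi^{[0,n]}(x)\text{ is freely homotopic to }c\}.
\end{align*}
These loops are not iterates of shorter ones, so they are embedded. Let $Z_0(Y,c)\subset Z(Y,c)$ consist of the points whose loop is unknotted in $S^3$.

\begin{lemma}\label{lem:degree}
The set $Z_0(Y,c)$ is open and closed in $\Fix(\phi^n)$, and its fixed point index
\begin{align*}
\deg(Y,c):=\ind\big(\phi^n,Z_0(Y,c)\big)\in\Z
\end{align*}
is the same for all $Y\in\mathcal Y$.
\end{lemma}
\begin{proof}
Let $Y_s$, $s\in[0,1]$, be a segment in $\mathcal Y$ with return maps $\phi_s$. On the compact set $\{(x,s):\phi_s^n(x)=x\}$ the loop through $x$ depends continuously on $(x,s)$ in the $C^1$-topology. Its free homotopy class is therefore locally constant. Where that class is $c$, the loop is embedded and its knot type is locally constant too. So the sets $Z_0(Y_s,c)\times\{s\}$ form an open and closed subset, and the homotopy invariance of the fixed point index applies.
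\end{proof}

Fixed points on $\partial\Sigma$ are allowed. As usual, their index is computed after attaching an outer collar to $\Sigma$ and composing with the retraction onto $\Sigma$.

\section{Unknotted orbits of the normal form}\label{s:model}
In this section the fibered knot is nontrivial, so that $\chi(\Sigma)<0$. We construct a field $Y_0\in\mathcal Y$ with the following property.

\begin{proposition}\label{prop:model}
There is a prime $c\in\pi_1(E)$ with $\deg(Y_0,c)\ne0$.
\end{proposition}

We start from Thurston's classification \cite{Thu}. The return map of a field in $\mathcal Y$ is isotopic to a map that permutes finitely many disjoint essential annuli and the complementary \emph{pieces}. Each piece has negative Euler characteristic, and its first return map is periodic or pseudo-Anosov. The core circles of the annuli sweep out closed surfaces in $S^3$. These must be separating tori, so no annulus has its sides exchanged. We choose a smooth representative $\phi_0$ as follows.

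On a periodic piece the first return map is taken to be an isometry of a hyperbolic metric with geodesic boundary. A point of such a piece is \emph{exceptional} if the first iterate that fixes it is a nontrivial rotation about it.

On a pseudo-Anosov piece we first collapse the boundary circles to marked points. The surface then carries a singular flat metric in which the first return map has derivative $\pm\operatorname{diag}(e^h,e^{-h})$, $h>0$. The cone angles are $p\pi$, with $p\ge1$ at marked points and $p\ge3$ at the other singular points. Near each of these points let $\zeta\in\R/p\pi\Z$ be the angle from a horizontal ray, and let $I$ be half the squared distance. The area form is $dI\wedge d\zeta$. In these coordinates the map is the time-one map of
\begin{align*}
\xi=h\,(2I\cos2\zeta\;\partial_I-\sin2\zeta\;\partial_\zeta),
\end{align*}
followed by a shift of $\zeta$ by a multiple of $\pi$. The field $\xi$ has the Hamiltonian $H=hI\sin2\zeta$, and both make sense for $I\le0$.

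We replace each marked point by the \emph{collar} $\{-1\le I\le0\}$. We replace each of the other singular points by the \emph{disc} obtained from this collar by collapsing $\{I=-1\}$. Fix a smooth function $\kappa(I)$ that equals $1$ for $I\ge-\frac14$, is positive for $I>-\frac12$, and vanishes for $I\le-\frac12$. We extend the map over the discs and collars by using $\kappa\xi$ in place of $\xi$. The result is a diffeomorphism of the piece in the given isotopy class.

In both cases the map is a rigid rotation near the boundary of the piece. On each annulus $\R/\Z\times[0,1]$ we can therefore take the first return map to be $(x,y)\mapsto(x+s(y),y)$, with $s$ monotone and constant near the ends. This defines $\phi_0$. Since it lies in the given isotopy class, it is the return map of some $Y_0\in\mathcal Y$.

A closed orbit of $Y_0$ will be called \emph{distinguished} if it passes through an exceptional point, through the center of a disc, or through a point of a pseudo-Anosov piece outside the discs and collars. The indices found below are those of Jiang and Guo \cite{JG}. We derive them for our model because we must also keep track of knot types.

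The space of flow lines of $Y_0$ in the universal cover of $E$ is the universal cover $\tilde\Sigma$ of $\Sigma$, and $\pi_1(E)$ acts on it. If $\theta_*(c)=n>0$, then $c^{-1}$ acts by a lift $f_c$ of $\phi_0^n$. The loops of duration $n$ freely homotopic to $c$ are the projections of the flow lines in $\Fix(f_c)$. The lifted pieces and annuli are arranged like a tree, and those preserved by $f_c$ form a subtree. By the \emph{cells} of a lifted pseudo-Anosov piece we mean its lifted discs, its lifted collars, and its remaining points.

\begin{lemma}\label{lem:cover}
Suppose that $\theta_*(c)>0$ and that $f_c$ preserves a lifted piece $\tilde F$.
\begin{itemize}
\item[(a)] If $F$ is pseudo-Anosov, then $f_c$ preserves at most one cell of $\tilde F$.
\item[(b)] If $F$ is periodic and $f_c|_{\tilde F}$ is not the identity, then either $f_c$ has exactly one fixed point in $\tilde F$ and preserves no boundary line, or it has no fixed point in $\tilde F$ and preserves at most one boundary line.
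\end{itemize}
\end{lemma}
\begin{proof}
(a) Collapsing the cells gives the metric completion of the universal cover of the flat surface punctured at the marked points. This is a CAT(0) space. The induced map is affine with derivative $\pm\operatorname{diag}(e^{kh},e^{-kh})$ for some $k\ge1$, and it sends geodesics to geodesics. If it fixed two points, it would preserve the geodesic joining them. This is impossible, because it multiplies the horizontal and vertical lengths of that geodesic by $e^{kh}$ and $e^{-kh}$.

(b) Here $\tilde F$ is a convex subset of the hyperbolic plane bounded by geodesics, and $f_c$ is an orientation preserving isometry. If it has a fixed point, it is a rotation. If it preserves a boundary line, it is a translation along that line.
\end{proof}

\begin{lemma}\label{lem:distinguished}
If a distinguished orbit $Q$ is unknotted, then its class $c$ is prime and $\deg(Y_0,c)\neq0$.
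\end{lemma}
\begin{proof}
Let $x\in Q\cap\Sigma$ have period $n$. Let $B$ be the disc with center $x$ if there is one, and $B=\{x\}$ otherwise. The stabilizer of a lift $\tilde B$ is infinite cyclic, and we may take $c$ to be its generator. By Lemma \ref{lem:cover}, $f_c$ preserves no boundary line of the lifted piece containing $\tilde B$, and
\begin{align*}
\emptyset\ne\Fix(f_c)\subset\tilde B .
\end{align*}
If $c=d^k$, then $d$ commutes with $c$. So $d$ preserves $\Fix(f_c)$, hence $\tilde B$, and is a power of $c$. Thus $c$ is prime.

It follows that $Z(Y_0,c)$ consists of the fixed points of $\phi_0^n$ in the $n$ images of $B$. If $B$ is a disc, their loops are one-strand braids in the solid torus swept out by $B$, so they are isotopic to $Q$. In all cases $Z_0(Y_0,c)=Z(Y_0,c)$ and $\deg(Y_0,c)=n\ind(\phi_0^n,B)$.

This index is $1$ at an exceptional point and $\pm1$ at a regular point of a pseudo-Anosov piece. For a disc it is determined by the map near a small circle $\{I=\delta\}$, $\delta>0$. It therefore equals the index of the pseudo-Anosov map at the singular point, which is $1-p$ if the rays are fixed and $1$ if they are rotated. Since $p\ge3$, it is not zero.
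\end{proof}

The pieces sweep out submanifolds of $E$. As every torus in $S^3$ separates, these are arranged like a tree. One of them, say $E'$, has connected boundary: take an end of the tree that does not contain $\partial E$, or $E$ itself if there are no annuli. It is the mapping torus of the first return map $\psi$ of a piece $F$. Since $\pi_1(E')$ is not abelian, Alexander's theorem shows that
\begin{align*}
V:=\overline{S^3\setminus E'}
\end{align*}
is a solid torus with knotted core. In particular $H_1(E')\cong\Z$ is generated by the meridian of $V$. On the other hand, $H_1(E')\cong\Z\oplus\operatorname{coker}(\psi_*-1)$. We conclude that
\begin{align}\label{eq:invertible}
\psi^*-1\text{ is invertible on }H^1(F;\R),
\end{align}
and that the fibration of $E'$ with fiber $F$ has degree $\pm1$ on the meridian. Hence $\partial F$ is a single circle, which forms a basis of $H_1(\partial E')$ together with the meridian. The torus $\partial E'$ is filled by parallel closed orbits of $Y_0$, and we distinguish two cases according to their slope.

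\begin{lemma}\label{lem:reeb}
If the orbits on $\partial E'$ are not meridians of $V$, then $E'$ contains an unknotted distinguished orbit.
\end{lemma}
\begin{proof}
We use the theorem of Hofer, Wysocki and Zehnder \cite{HWZ96}: \emph{the Reeb field of every contact form on $S^3$ has an unknotted closed orbit.} It assumes neither tightness nor nondegeneracy, and the orientation of $S^3$ plays no role in it. The contact form will come from a variant of the constructions in \cite{TW,CH}.

If $F$ is pseudo-Anosov, we replace $\kappa\xi$ by the Hamiltonian field of $\kappa H$. This changes $\psi$ by an isotopy inside the discs and the collar, which remain invariant. The new field is still tangent to the lines $\zeta\in\frac\pi2\Z$. Now $\psi$ preserves an area form $\omega$, as it does if $F$ is periodic.

Orient $F$ by $\omega$ and let $A=\int_F\omega$. Near $\partial F$ there are coordinates $(a,x)\in(A-\delta,A]\times\R/\Z$ with
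\begin{align*}
\omega=da\wedge dx,\qquad \psi(a,x)=(a,x+r).
\end{align*}
Choose a primitive $\beta$ of $\omega$ that equals $a\,dx$ near $\partial F$. Because $\partial F$ is connected, every class in $H^1(F;\R)$ contains a form vanishing near $\partial F$. By \eqref{eq:invertible} we can add such a form to $\beta$ and achieve $\psi^*\beta-\beta=d\tau$. The function $\tau$ equals a constant $\tau_0$ near $\partial F$. After adding a large constant we have $\tau>0$. Then $\lambda=dt+\beta$ descends to a contact form on
\begin{align*}
(F\times\R)\big/\,(z,t)\sim(\psi(z),t-\tau(z))\ \cong\ E',
\end{align*}
and its Reeb field $\partial_t$ has the same orbits as the suspension of $\psi$.

The boundary torus is the quotient of the $(x,t)$-plane by the lattice spanned by $(1,0)$ and $(-r,\tau_0)$. So far $r$ is defined modulo $1$. We fix it by requiring that $(-r,\tau_0)$ represent the meridian of $V$. This choice does not depend on the additive constant in $\tau$, and the hypothesis says that $r\ne0$. Replacing $(\omega,x)$ by $(-\omega,-x)$ changes the sign of $r$. So we may assume $r>0$, and then $\tau_0>rA$.

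Write $(x,t)=v_1(1,0)+v_2(-r,\tau_0)$ with $v_1,v_2\in\R/\Z$, and set $\varrho^2=\tau_0-ra$. Near the boundary,
\begin{align*}
\lambda=r^{-1}(\tau_0-\varrho^2)\,dv_1+\varrho^2\,dv_2 .
\end{align*}
Regard $(\varrho,2\pi v_2)$ as polar coordinates on the meridian discs $\{\varrho^2\le\tau_0-rA\}$ of $V$. The same formula then extends $\lambda$ smoothly over $V$. There $\lambda\wedge d\lambda=r^{-1}\tau_0\,dv_1\wedge d(\varrho^2)\wedge dv_2$, so $\lambda$ is a contact form on $S^3$. Its Reeb field on $V$ is $(r\partial_{v_1}+\partial_{v_2})/\tau_0$.

Let $Q$ be an unknotted closed Reeb orbit. Every closed orbit in $V$, including those on $\partial E'$, is nonzero in $H_1(V)$ and hence knotted by \eqref{eq:satellite}. So $Q$ lies in the interior of $E'$.

If $F$ is periodic, the orbits through non-exceptional points are all isotopic to those on $\partial E'$. Thus $Q$ is distinguished.

Let $F$ be pseudo-Anosov. In the collar, the Hamiltonian flow changes $\zeta$ by at most $\pi/2$ over any time. A closed orbit through the collar is therefore homologous, in the thickened torus swept out by the collar, to a positive multiple of an orbit on $\partial E'$. It is knotted by \eqref{eq:satellite}. If $Q$ passes through a disc, it is a closed braid in the solid torus swept out by that disc, and the orbit through the center is unknotted by \eqref{eq:satellite}. In the remaining case $Q$ itself is distinguished.
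\end{proof}

\begin{lemma}\label{lem:meridian}
Suppose that the orbits on $\partial E'$ are meridians of $V$, and let $c$ be their class. Then either some distinguished orbit is unknotted, or $c$ is prime and $\deg(Y_0,c)<0$.
\end{lemma}
\begin{proof}
Here $\psi$ fixes $\partial F$ pointwise. If $\psi$ were periodic it would be the identity, contrary to \eqref{eq:invertible}. So $F$ is pseudo-Anosov. We choose $c$ such that $f_c$ fixes a boundary line of a lift of $F$ pointwise.

We determine $\Fix(f_c)$ by moving along the tree away from this line. Suppose we enter a lifted piece or annulus through a line that is fixed pointwise.
\begin{itemize}
\item A periodic piece is then fixed pointwise, by Lemma \ref{lem:cover}(b).
\item In a pseudo-Anosov piece only the adjacent collar is preserved, by Lemma \ref{lem:cover}(a). On it $f_c$ is a positive time map of $\kappa\xi$. Along each nonconstant trajectory of $\kappa\xi$, either $\zeta$ or $I$ is strictly monotone. So the fixed set consists of the band $\{I\le-\frac12\}$ and the \emph{saddles} $I=0$, $\zeta\in\frac\pi2\Z$.
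\item On an annulus $f_c(x,y)=(x+\tilde s(y),y)$ with $\tilde s$ monotone. Either the whole strip is fixed, or the fixed set is a band along the entrance line and the opposite line is translated. In the second case there are no fixed points beyond that line. For a periodic neighbor this is Lemma \ref{lem:cover}(b). For a pseudo-Anosov neighbor it follows from Lemma \ref{lem:cover}(a), since on the adjacent collar $f_c$ moves $\zeta$ by at least $\pi/2$.
\end{itemize}
Consequently $\Fix(f_c)$ is the union of a simply connected surface $\tilde N$, made of periodic pieces and bands, and of the saddles in the collars that meet $\tilde N$.

The closed orbits corresponding to the non-exceptional points of $\tilde N$ form a connected continuous family. It contains a meridian of $V$, so all its members are unknotted. If $\tilde N$ contains an exceptional point, the orbit through that point is unknotted by \eqref{eq:satellite}, and we are done. Assume that there is none. Then every point of $\tilde N$ has stabilizer $\langle c\rangle$.

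Suppose $c=d^k$. Then $d$ preserves $\Fix(f_c)$ and hence $\tilde N$. It acts on the interior of $\tilde N$, which is a plane, as an orientation preserving homeomorphism of finite order. By Brouwer's theorem it has a fixed point there, so $d\in\langle c\rangle$. Thus $c$ is prime.

Put $n=\theta_*(c)$, and let $N\subset\Sigma$ be the union of the $\phi_0$-images of the projection of $\tilde N$. This is a compact surface with $\chi(N)\le0$. The set $Z(Y_0,c)$ consists of $N$ and the saddles in the collars meeting $N$. The orbit of a saddle is a simple closed curve on the torus swept out by $\{I=0\}$, parallel to the orbits through $\{I=-1\}$. So it is unknotted as well, and $Z_0(Y_0,c)=Z(Y_0,c)$.

To compute the index, let $U$ be a thin closed regular neighborhood of the union of $N$ and these collars. It contains no further fixed points of $\phi_0^n$. On $U$ the map $\phi_0^n$ is the time-one map of a vector field which is zero on $N$, a positive constant multiple of $\kappa\xi$ near each collar, and $\tilde s(y)\partial_x$ in the annuli. For $0<t\le1$ its time-$t$ maps have no fixed points on $\partial U\setminus\partial\Sigma$. Hence $\deg(Y_0,c)$ is the total index of this field in $U$.

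By the Poincar\'e--Hopf theorem this index is $\chi(U)=\chi(N)$ plus the winding of the field relative to the normal along $\partial U$. A circle in an annulus contributes nothing, since the field is tangent to it. Neither does $\partial\Sigma$, by our convention on boundary points. Along a circle $\{I=\delta\}$ the field $\xi$ has $2p$ hyperbolic sectors and contributes $-p$. At least one circle of the last kind occurs, so
\begin{align*}
\deg(Y_0,c)=\chi(N)-\sum_{\text{collars meeting }N}p<0 .
\end{align*}
\end{proof}

Lemmas \ref{lem:distinguished}, \ref{lem:reeb} and \ref{lem:meridian} together prove Proposition \ref{prop:model}.

\section{The a priori estimate}\label{s:apriori}
For long closed orbits of one fixed right-handed field, the quadratic growth of the genus is due to Dehornoy and Rechtman \cite{DR}. We need a lower bound that holds along a sequence of perturbations.

\begin{proposition}\label{prop:apriori}
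Let $X$ be a right-handed field without closed orbits. Let $Y_j\to X$ in $C^1$, and let $P_j$ be a closed orbit of $Y_j$ with period $T_j$. After passing to a subsequence, every $P_j$ is binding, and there is $c_0>0$ with
\begin{align}\label{eq:apriori}
\tfrac12c_0\,T_j^2\le 2g(P_j)-1 .
\end{align}
\end{proposition}
\begin{proof}
Constants $C$ do not depend on $j$. Since $X$ has no zeros and no closed orbits, $T_j\to\infty$. We may assume that the measures $\mu_j=\mu_{P_j}$ converge weakly to an $X$-invariant probability measure $\mu$. Put $u_j=u_{Y_j,\mu_j}$ and $u=u_{X,\mu}$. We first show that
\begin{align}\label{eq:uniform}
u\text{ is continuous and }u_j\to u\text{ uniformly on }S^3.
\end{align}

Fix $R>1$. As $X$ has no closed orbits,
\begin{align*}
3\delta:=\min\{|\Phi_X^tq-q|:\ q\in S^3,\ 1\le t\le R\}>0 .
\end{align*}
For large $j$ the corresponding minimum for $Y_j$ exceeds $2\delta$. The times in $[0,R]$ at which an orbit of $Y_j$ lies in a given ball $B_\delta(p)$ are then contained in an interval of length $1$. The invariance of $\mu_j$ and Lemma \ref{lem:passage} give
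\begin{align*}
\int_{B_\delta(p)}|G_{Y_j}(p,\cdot)|\,d\mu_j
=\frac1R\int\!\!\int_0^R\big(\mathbf 1_{B_\delta(p)}|G_{Y_j}(p,\cdot)|\big)(\Phi_{Y_j}^tq)\,dt\,d\mu_j(q)\le\frac CR .
\end{align*}
The same bound holds for $X$ and $\mu$. Multiply the kernels by a continuous function of $|p-q|$ with values in $[0,1]$ that vanishes near $0$ and equals $1$ on $[\delta,\infty)$. This changes $u_j$ and $u$ by at most $C/R$. The new kernels are continuous and converge uniformly, so their integrals are continuous in $p$ and converge uniformly. As $R$ is arbitrary, \eqref{eq:uniform} follows.

By Definition \ref{def:rh} and ergodic decomposition, $\int u\,d\nu=\Lk(\mu,\nu)>0$ for every $X$-invariant probability measure $\nu$. These measures form a compact set, so the integral has a minimum $c_0>0$. Weak limits of $Y_j$-invariant measures are $X$-invariant. By \eqref{eq:uniform} we obtain, for large $j$,
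\begin{align}\label{eq:positive}
\int u_j\,d\nu\ge\tfrac12c_0\quad\text{for every $Y_j$-invariant probability measure }\nu .
\end{align}

Next we estimate $\slk(P_j)$. Fix a smooth unit field $e$ orthogonal to $X$. For large $j$ it is uniformly transverse to $Y_j$. Let $x(t)$ parametrize $P_j$, and consider the push-off
\begin{align*}
y(t)=\cos\eps\;x(t)+\sin\eps\;e(x(t)).
\end{align*}
It satisfies $|\dot y-Y_j(y)|\le C\eps$. For $|t'-t|$ below a fixed small constant we have $|y(t)-x(t')|\ge(\eps+|t'-t|)/C$. On the rest of $P_j$, and for small $\eps$, the distance to $y(t)$ is bounded below by a positive constant depending only on $j$. Since $|L(p,v;q,w)|\le C|v||w|\,|p-q|^{-2}$, the norm of $b_{P_j}$ at $y(t)$ is at most $C/\eps+C_j$, with $C_j$ independent of $\eps$. Together with \eqref{eq:bP} this yields
\begin{align*}
\slk(P_j)=\int_0^{T_j}b_{P_j}(\dot y)\,dt\ \ge\ T_j\int_0^{T_j}u_j(y(t))\,dt-CT_j(1+\eps C_j).
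\end{align*}
We replace $u_j$ by $u-\|u_j-u\|_\infty$ and let $\eps\to0$. For large $j$ we find
\begin{align}\label{eq:sl}
\slk(P_j)\ge T_j^2\Big(\int u\,d\mu_j-\|u_j-u\|_\infty\Big)-CT_j\ge\tfrac12c_0\,T_j^2 .
\end{align}

By \eqref{eq:class} and \eqref{eq:sl}, $\rho(P_j)>0$ for large $j$. In view of \eqref{eq:positive}, Lemma \ref{lem:binding} shows that $P_j$ is binding. Lemma \ref{lem:euler} now turns \eqref{eq:sl} into \eqref{eq:apriori}.
\end{proof}

\section{Existence results}\label{s:existence}
\begin{proof}[Proof of Theorem \ref{thm:fibered}]
After a change of time, $Y\in\mathcal Y$. If the knot is trivial, then $\Sigma$ is a disc and the return map has a fixed point. Its orbit is a one-strand braid in an unknotted solid torus, so it is unknotted. If the knot is nontrivial, Lemma \ref{lem:degree} and Proposition \ref{prop:model} give a prime class $c$ with
\begin{align*}
\deg(Y,c)=\deg(Y_0,c)\ne0 .
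\end{align*}
Hence $Z_0(Y,c)$ is not empty.
\end{proof}

\begin{lemma}\label{lem:unknot}
A vector field on $S^3$ with a binding closed orbit $K$ has an unknotted closed orbit.
\end{lemma}
\begin{proof}
We may assume that $K$ is knotted. Pushing radially away from $K$, we identify $E_K$ with the exterior of $K$ without changing the knot types of interior loops. Theorem \ref{thm:fibered} gives an unknotted closed orbit of the lifted field. A closed orbit on $\partial E_K$ runs a positive number of times along $K$, so it is knotted by \eqref{eq:satellite}. The unknotted orbit therefore lies in the interior of $E_K$, which is $S^3\setminus K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Suppose first that $X$ has no closed orbit. By Pugh's general density theorem \cite{Pugh} and the Kupka--Smale theorem, the hyperbolic zeros and closed orbits of a $C^1$-generic vector field are dense in its nonwandering set. Fields near $X$ have no zeros, and hyperbolic closed orbits survive smoothing. So there are smooth fields $Y_j\to X$ in $C^1$ with closed orbits $K_j$. By Proposition \ref{prop:apriori} we may assume that all $K_j$ are binding. By Lemma \ref{lem:unknot} each $Y_j$ has an unknotted closed orbit $P_j$. Proposition \ref{prop:apriori}, applied this time to the $P_j$, gives
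\begin{align*}
0<\tfrac12c_0\,T_j^2\le2g(P_j)-1=-1
\end{align*}
along a subsequence, which is absurd.

Thus $X$ has a closed orbit. All closed orbits of $X$ are binding by Definition \ref{def:rh} and Lemma \ref{lem:binding}. Lemma \ref{lem:unknot} provides an unknotted one, $P$. It is binding too, and its pages are discs. By Ghys's theorem (\cite{Ghys}, \cite[Thm.~1.1]{FH}), $P$ binds an open book whose pages are embedded global surfaces of section. Being fibers of the unknot, they are discs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Identify $E_P$ with $D^2\times\R/\Z$ so that $\theta$ is the second projection and the circles $\{z\}\times\R/\Z$, $z\in\partial D^2$, are homotopic in $\partial E_P$ to meridians of $P$.

(i) The claim is trivial for $P$. Any other closed orbit $Q$ is a closed braid, say with $n$ strands and exponent sum $w$. A nonzero constant field on $D^2$ defines a field $e_0$ tangent to the pages, hence transverse to $X$. The push-off of $Q$ along $e_0$ links $Q$ exactly $w$ times.

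Consider a circle $\{z\}\times\R/\Z$ near the boundary. Along it the inward normal of the page does not turn relative to $e_0$. As in the proof of Lemma \ref{lem:euler}, this normal is close to the radial direction, which turns once positively relative to $e$. This circle generates $H_1(S^3\setminus P)$, so $e$ turns $-n$ times relative to $e_0$ along $Q$. Since $Q$ is binding, Lemma \ref{lem:euler} gives
\begin{align*}
w-n=\slk(Q)=2g(Q)-1 .
\end{align*}
The number $w-n$ is the self-linking number of the braid as a transverse knot in the standard contact structure \cite{Ben}. By \cite{Pla}, the Ozsv\'ath--Szab\'o invariant satisfies $w-n\le2\tau(Q)-1$, and always $\tau(Q)\le g(Q)$. Hence $\tau(Q)=g(Q)$. A fibered knot with this property is strongly quasipositive by a theorem of Hedden \cite{Hed}.

(ii) The return map of the closed disc $D^2$ has a fixed point. If it lies on $\partial D^2$, its orbit covers $P$ some number $k\ge1$ of times while $\theta$ increases by $1$, and then $\rho(P)=1/k$. Otherwise its orbit is a one-strand braid with axis $P$, and the two orbits form a Hopf link.
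\end{proof}

\end{document}
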